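\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\zb}{{\bar z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
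\newcommand{\Span}{\operatorname{span}}

\begin{document}

\title{The Moduli of Embedded Willmore Spheres in Large Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Willmore sphere in $S^n$ is an immersion of $S^2$ which is critical for the
energy $\int(1+|H|^2)\,dA$. For $n\le 4$, every embedded Willmore sphere is
round. We classify the embedded Willmore spheres in $S^n$, $n\ge 7$, up to
isotopy through Willmore embeddings. Their energies are $4\pi$ and $4\pi d$ for
all integers $d\ge 4$, and there is exactly one class of each energy. (The
lower bound $16\pi$ for a non-round embedded Willmore sphere holds for every
$n$, and all of these energies already occur in $S^6$.)
\end{abstract}

\maketitle

\section{Introduction and Results}

Let $y:S^2\to S^n$ be a smooth immersion into the unit sphere, with mean
curvature vector $H$. The energy
$$
\cW(y)=\int_{S^2}(1+|H|^2)\,dA
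$$
is invariant under M\"obius transformations, and its critical points are the
Willmore spheres. We study the spaces
$$
\cE_d(n)=\{y:S^2\to S^n \ :\ y \mbox{ is a Willmore embedding and }
\cW(y)=4\pi d\},
$$
with the $C^\infty$ topology.

Bryant showed that the Willmore spheres in $S^3$ are the inversions of minimal
surfaces with embedded planar ends \cite{Br}. In $S^4$ one must add the twistor
projections of rational curves \cite{Ej,Mu,Mo}. Apart from the round sphere,
none of these surfaces is embedded: those of the first kind have a multiple
point, and those of the second have non-zero normal Euler number. The situation
changes in higher codimension, where Bor\r{u}vka's minimal sphere in $S^6$ is
embedded and has energy $24\pi$. Dorfmeister and Wang found Willmore spheres of
a new type in $S^6$ by loop group methods \cite{DW}. Ma, Wang and Wang
classified the Willmore spheres in $S^5$ \cite{MWW}. To our knowledge, neither
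the energies nor the isotopy classes of embedded Willmore spheres have been
determined for any $n\ge5$.

We prove the following.

\begin{thm}\label{thm:main}
\mbox{}
\begin{enumerate}
\item For every $n$, an embedded Willmore sphere in $S^n$ is either round or
has energy $4\pi d$ for an integer $d\ge 4$.
\item If $n\ge 6$, then $\cE_d(n)$ is non-empty for every integer $d\ge4$.
\item If $n\ge 7$, then $\cE_d(n)$ is path connected for $d=1$ and for every
integer $d\ge 4$.
\end{enumerate}
\end{thm}

\begin{rem}
{\rm We do not determine which energies occur for $n=5$, or the number of
components for $n=6$. The integrality of $d$ is a preliminary step, and does
not use embeddedness. It was conjectured in \cite{MWW}, where an argument based
on an observation of Burstall gives $2d\in\Z$.}
\end{rem}

Section \ref{sec:curves} describes Willmore spheres by rational curves of
lattices. This adapts the extended solutions of Uhlenbeck \cite{Uh}, in Segal's
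Grassmannian form \cite{Se}; compare \cite{DW}. Section \ref{sec:embedded}
identifies the curves which, up to the action of the loop group, give
embeddings. Section \ref{sec:flow} uses a $\C^*$-action to deform each such
curve to a null curve in the six-dimensional quadric. The method of moving a
curve into general position and then applying a $\C^*$-action is due, for
harmonic maps, to Guest and Ohnita \cite{GO}; see also \cite{BG}. Here the
action has to be chosen so that the limit still gives an embedding. Section
\ref{sec:connected} shows that the limiting curves form a connected family,
and completes the proof of Theorem \ref{thm:main}.

\section{The Willmore Curves}\label{sec:curves}

Let $X=\PP^1$. Let $V$ be the complexification of $\R^{n+1,1}$, with its
bilinear form $(\ ,\ )$, and regard $S^n$ as the projectivized light cone. A
conformal immersion $y:X\to S^n$ has local lifts $Y$ with $(Y_z,Y_\zb)=1/2$.
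Set
$$
U=\Span(Y,Y_\zb)\ \subset\ S=\Span(Y,Y_z,Y_\zb,Y_{z\zb}),
$$
and let $D$ be the induced connection on $S^\perp$. One has
$$
Y_{zz}=-\tfrac12\sigma Y+\kappa,\qquad
(\kappa,\bar\kappa)=(Y_{z\zb},Y_{z\zb}),
$$
for a function $\sigma$ and a section $\kappa$ of $S^\perp$. We need the
following standard facts \cite{BPP,Ej,MWW}.
\begin{enumerate}
\item[(a)] The section $\omega=D_\zb D_\zb\kappa+\frac12\bar\sigma\kappa$ is
real. It vanishes if and only if $y$ is Willmore.
\item[(b)] $\cW(y)=4\pi+4\int(\kappa,\bar\kappa)\,d^2z$, where $d^2z$ is
Lebesgue measure. In particular, $\cW(y)\ge4\pi$, with equality only for round
spheres.
\item[(c)] If $y$ is Willmore, then it is real analytic and $S$ is a harmonic
map. Equivalently \cite{Uh}, if $d=\cD+\cN$ is the splitting of the trivial
connection into parts preserving and exchanging $S$ and $S^\perp$, then
$d^\lambda=\cD+\lambda^{-1}\cN_z\,dz+\lambda\cN_\zb\,d\zb$ is flat for all
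$\lambda\in\C^*$.
\end{enumerate}

Fix the complexification $V_0$ of a subspace of signature $(3,1)$, its
orthogonal complement $V_1$, and an isotropic plane $U_0\subset V_0$. Put
$t=\lambda^2$, $R=\C[t,t^{-1}]$ and
$$
M=RV_0\oplus\lambda RV_1 .
$$
This is a free $R$-module of rank $n+2$, and $(\ ,\ )$ extends to an $R$-valued
form on it. Conjugation on $M$ is defined by $\bar\lambda=\lambda^{-1}$. Let
$\la v,w\ra$ be the constant term of $(v,w)$, and let $A^\vee$ be the
annihilator of a subspace $A$ under $\la\ ,\ \ra$. Subscripts on $M$ refer to
the degree in $\lambda$.

A {\em lattice} is a $\C[t]$-submodule $A$ with
$M_{>c}\subset A\subset M_{\ge-c}$ for some $c$. An {\em opposite lattice} is
the conjugate of a lattice. Either is determined by its intersection with the
finite-dimensional space $F=M_{\ge -c}\cap M_{\le c}$. In a family, $c$ is
always understood to be fixed. The lattice $A$ is {\em self-dual} if
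$A=A^\vee$, that is, if $t^{-1}(\ ,\ )$ is a unimodular $\C[t]$-valued form on
$A$. Then $A\cap F$ is a maximal isotropic subspace of $F$.

Let $\cL$ be the component of the space of self-dual lattices containing
$U_0\oplus M_{>0}$. The dimension of the intersection of two maximal isotropic
subspaces is locally constant modulo $2$, and $U_0\cap\bar U_0$ is a line.
Hence $\dim A\cap\bar A$ is odd for every $A\in\cL$.

A holomorphic map $A:X\to\cL$ gives a vector bundle $A\cap F$ on $X$. We write
its degree as $-2d$, and call $d$ the {\em degree} of $A$. It is an integer,
because the determinant of the tautological bundle on the variety of maximal
isotropic subspaces is the square of the pure spinor line bundle \cite{Ch}. Let
$A^{(1)}(z)$ be the span of the values and first derivatives at $z$ of the local
holomorphic sections of $A$.

\begin{defin}
A Willmore curve is a holomorphic map $A:X\to\cL$ such that $W=A^{(1)}$
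satisfies, at every point,
$$
\dim W/A=2,\qquad (W^{(1)},W)\subset\C[t].
$$
Set $P=W^\vee$. The curve is regular if $P\cap\bar A=0$ at every point.
\end{defin}

We have $tW\subset P\subset A\subset W$. Since
$\la a_z,b\ra=-\la a,b_z\ra$ for sections $a,b$ of $A$, the lattice $P$ is the
kernel of $\partial_z:A\to W/A$.

\begin{thm}\label{thm:corr}
\mbox{}
\begin{enumerate}
\item Let $A$ be a regular Willmore curve of degree $d$. Then $A\cap\bar A$ is
a line, and its value at $\lambda=1$ is a conformal Willmore immersion $y_A$ of
energy $4\pi d$.
\item Up to the identity component of the M\"obius group, every conformal
Willmore immersion of $X$ is of the form $y_A$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The dimension of $A\cap\bar A$ is odd and at most $\dim A/P=2$. Let $Y$ be
a smooth real generator. It vanishes at no $t_0\in\C^*$, for otherwise
$Y/(t-t_0)$ would be a second element of $A\cap\bar A$. Since $\bar A$ is
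antiholomorphic and $Y\notin P$, we have
$$
Y_z\in W\cap\bar A,\qquad Y_z\notin A .
$$
Recall that $(W,W)\subset\C[t]$ and $(A,A)\subset t\C[t]$. So the form is
independent of $\lambda$ on $W\cap\bar W$, and is zero on $W\cap\bar A$.

Suppose $(Y_z,Y_\zb)=0$ at some point. As the form is Lorentzian, $Y_z$ is
proportional to $Y$ for $|\lambda|=1$, so $Y_z=fY$ with $f\in R$. Since
$Y_z\notin A$, a negative power of $t$ occurs in $f$. This gives
$Y\in tW\subset P$, a contradiction. Thus $[Y]$ is a conformal immersion for
each $|\lambda|=1$, and we may normalize $(Y_z,Y_\zb)=1/2$ for all $\lambda$ at
once. We form $S,\sigma,\kappa,\omega$ as above, now depending on $\lambda$.

The four-dimensional space $S$ lies in $W\cap\bar W$ and is non-degenerate, so
$W=S\oplus P$. Let $\pi$ be the $R$-linear orthogonal projection of $M$ onto
$S^\perp$. For $w\in W$ we have $w-\pi w\in\C[t]S\subset W$, and therefore
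$\pi W\subset P$. By conjugation, $\pi\bar W\subset\bar P$. It follows that
$\kappa=\pi Y_{zz}$ lies in $\bar P$, and that $D_\zb=\pi\partial_\zb$
preserves $\bar P\cap S^\perp$. Moreover,
$$
\sigma=4(Y_{zz},Y_{z\zb})\in(W^{(1)},W)\cap(\bar W,\bar W)\subset\C .
$$
Hence $\omega\in\bar P$. By (a), $\omega\in P\cap\bar P=0$, and $y_A$ is
Willmore.

To compute the energy, use the Hermitian form $h(v,w)=\la v,\bar w\ra$. We have
$\dim W\cap\bar W=4+\dim P\cap\bar P=4$, so $W\cap\bar W=S$ and
$W\cap\bar P=0$. Thus $M=W\oplus\bar P$ is an $h$-orthogonal decomposition. The
second fundamental form $\beta:W\to\bar P$, induced by $\partial_z$, kills $A$
and sends $Y_z$ to $\kappa$. In the $h$-orthogonal sum
$$
W=\C Y_z\oplus\C Y_\zb\oplus\Span(Y,Y_{z\zb})\oplus P,
$$
only the first term contributes to the trace of $\beta^*\beta$; in the third,
$\beta$ kills the null vector $Y$. The trace is therefore
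$2(\kappa,\bar\kappa)$, which is independent of $\lambda$. The Chern--Weil
formula and (b) give
$$
\deg(W\cap F)=-\frac1\pi\int 2(\kappa,\bar\kappa)\,d^2z=2-\frac{\cW(y_A)}{2\pi}.
$$
Finally, $(W/A)^*\cong A/P\cong (W/A)\otimes\Omega^1_X$, so $\deg W/A=2$. Hence
$2d=\cW(y_A)/2\pi$.

(2) We may assume that $(S,U)=(V_0,U_0)$ at a point $z_0$. Put $a=\cN_z$ and
$b=\cN_\zb$. By (c) there is a unique $\Phi_\lambda:X\to\mathrm{SO}(V)$ with
$$
\Phi_z=(\lambda^{-1}-1)\Phi a,\qquad \Phi_\zb=(\lambda-1)\Phi b,\qquad
\Phi(z_0)=1 .
$$
It carries $d^\lambda$ to the trivial connection, is real for $|\lambda|=1$,
and is the identity for $\lambda=1$.

Uhlenbeck's argument \cite{Uh} shows that $\Phi$ is a Laurent polynomial in
$\lambda$. Indeed, flatness gives $a_\zb=ba-ab$, and so
$$
\Phi_{z\zb}+\Phi_\zb\, a+\Phi_z\, b=0 .
$$
This elliptic equation does not involve $\lambda$. Its solutions on $X$ form a
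finite-dimensional space of real analytic functions, so they are determined by
their $m$-jets at $z_0$ for some $m$. Each Laurent coefficient of $\Phi$ is a
solution, and the $m$-jet of $\Phi$ at $z_0$ involves only the powers
$\lambda^k$ with $|k|\le m$. The other coefficients thus vanish.

The reflection in $S$ conjugates $d^\lambda$ to $d^{-\lambda}$. Consequently,
$\Phi$ maps $RS\oplus\lambda RS^\perp$ onto $M$. Define
$$
A=\Phi\,(U\oplus\lambda S^\perp\oplus\lambda^2S\oplus\lambda^3S^\perp
\oplus\cdots).
$$
We have $\cD_\zb U\subset U$, $U+\cD_zU=S$ and $\cN_zU=0$. By skew-symmetry,
$\cN_zS^\perp\subset U$. So $A$ is a holomorphic map to $\cL$, with
$$
W=\Phi(S\oplus\lambda S^\perp\oplus\cdots),\qquad
W^{(1)}\subset\Phi(\lambda^{-1}S^\perp)\oplus W,\qquad
P=\Phi(\lambda S^\perp\oplus\lambda^2S\oplus\cdots).
$$
It is a regular Willmore curve, and $A\cap\bar A$ is spanned by $\Phi Y$.
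\end{proof}

\section{The Admissible Curves}\label{sec:embedded}

For $A,A'\in\cL$, let $\delta(A,A')=\dim A/(A\cap A')$. This number is even.

\begin{defin}
A Willmore curve $A$ is admissible if it is injective and
$\delta(A(z),A(z'))\ge4$ for some $z,z'\in X$. Denote by $\cC_d$ the space of
admissible curves of degree $d$.
\end{defin}

An admissible curve need not be regular. For fixed $c$, the admissible curves
of degree $d$ form a quasi-projective variety. So paths in $\cC_d$ may be taken
to be semi-algebraic.

\begin{prop}\label{prop:necessary}
Let $A$ be a regular Willmore curve of degree $d\ge2$. If $y_A$ is an
embedding, then $A$ is admissible.
\end{prop}

\begin{proof}
The curve $A$ is injective because $y_A$ is. Suppose that
$\delta(A(z),A(z'))=2$ for all $z\ne z'$. Let $\cA_1,\cA_2$ be the two
pull-backs of $A\cap F$ to $X\times X$, and let $\Delta$ be the diagonal. The
form $\la\ ,\ \ra$ gives a pairing
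$$
\cA_1\otimes\cA_2\longrightarrow\cO(-\Delta).
$$
Its rank is $2$ off $\Delta$. On $\Delta$ it is given by $\la a,b_z\ra$, and
again has rank $2$. Its left and right kernels agree off $\Delta$. So they are
one subbundle $\cK$ of the trivial bundle with fiber $F$, and $\cK$ restricts
to $P\cap F$ on $\Delta$.

The quotients $\cQ_i=\cA_i/\cK$ satisfy $\cQ_2\cong\cQ_1^*(-\Delta)$. Since
$c_1(\cA_1)+c_1(\cA_2)=-2d\Delta$, we find
$$
c_1(\cK)=-(d-1)\Delta,\qquad c_1(\cQ_1)\cdot\Delta=-2 .
$$
The bundle $\cA_1$ is pulled back from a curve, so
$$
0=c_2(\cA_1)=c_2(\cK)+2(d-1)+c_2(\cQ_1).
$$
Now $c_2(\cK)\ge0$, because $\cK^*$ is globally generated
\cite[Example 12.1.7]{Fu}. Hence $c_2(\cQ_1)<0$, and every smooth section of
$\cQ_1$ has a zero.

A global real generator $Y(z)$ of $A(z)\cap\bar A(z)$ defines such a section.
By regularity it has no zero on $\Delta$. So $Y(z)\in A(z')$ for some
$z\ne z'$. As $Y(z)$ is real, $y_A(z)=y_A(z')$, a contradiction.
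\end{proof}

The converse holds after a translation. Let $U_0'$ be an isotropic complement
to $U_0$ in $V_0$. The space $U_0\oplus\lambda V_1\oplus tU_0'$ generates $M$
freely, and $t^{-1}(\ ,\ )$ is constant on it. This identifies $\cL$ with the
affine Grassmannian of $\mathrm{Spin}_{n+2}$. Let $G$ be the image of
$\mathrm{Spin}_{n+2}(R)$ in $\mathrm{SO}(M)$. It preserves $\cC_d$, and its Lie
algebra is
$$
\g=\mathfrak{so}_{n+2}\otimes R=\textstyle\bigwedge^2_RM,\qquad
(a\wedge b)v=(a,v)b-(b,v)a .
$$
A {\em polynomial family} in $G$ is a map
$$
g(u)=\exp(u_1\xi_1)\cdots\exp(u_m\xi_m),\qquad u\in\C^m,
$$
where each $\xi_i$ is a power of $t$ times a nilpotent element of
$\mathfrak{so}_{n+2}$. Since $R$ is a Euclidean ring, every element of $G$ is a
value of such a family \cite{St}.

\begin{prop}\label{prop:general}
Let $n\ge6$.
\begin{enumerate}
\item Let $A_s$, $s\in I$, be a semi-algebraic family in $\cC_d$. Assume that
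$I$ is a point, or that $I=[0,1]$ and $n\ge7$. Then there are a polynomial
family $g$ and arbitrarily small values of $u$ such that every $g(u)A_s$ is
regular and defines an embedding.
\item Let $A\in\cC_d$, and let $B$ be a self-dual opposite lattice meeting the
members of $\cL$ in odd dimension. After a translation of $A$ by an element of
$G$, each $A(z)\cap B$ is a line, and its image in $B/t^{-1}B$ defines an
embedding $X\to\PP(B/t^{-1}B)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove the two parts together. For $A\in\cL$ and $\xi\in\g$, use the notation
$$
\begin{array}{llll}
\mbox{in (1):}&\Omega=\bar A,&\xi^*=\bar\xi,&
\ev=\mbox{evaluation at }\lambda=1;\\
\mbox{in (2):}&\Omega=B,&\xi^*=0,&\ev:B\to B/t^{-1}B .
\end{array}
$$
When $A$ moves by $\xi$, the space $\Omega$ moves by $\xi^*$. The difference
$\zeta=\xi-\xi^*$ ranges over the imaginary elements of $\g$ in (1), and over
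all of $\g$ in (2). In (2) we take $I$ to be a point.

Choose $k$ so large that $\mathfrak s=\mathfrak{so}_{n+2}\otimes t^k\C[t]$
preserves all the lattices $A_s(z)$ and $W_s(z)$. Let $\mathfrak h$ be the
algebra of real elements of $\g$ in (1), and the stabilizer of $B$ in (2). Then
$\mathfrak s+\mathfrak h$ has finite codimension in $\g$. Choose a polynomial
family whose $\xi_i$ span $\g$ modulo $\mathfrak s+\mathfrak h$, and let
$T_u\subset\g$ be the image of $dg\cdot g^{-1}$ at $u$. The equality
$$
\g=T_u+g(u)\mathfrak s\,g(u)^{-1}+\mathfrak h
$$
holds at $u=0$. It is a rank condition in finite dimensions, because the middle
term contains $\mathfrak{so}_{n+2}\otimes t^{k'}\C[t]$ for a fixed $k'$. So it
holds on a ball $O$ about $0$.

We fix $s$ and a point $z$, or a pair $z\neq z'$, and bound the real
codimension in $O$ of several conditions on the translated lattices. The middle
term above does not move these lattices, and $\mathfrak h$ preserves each
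condition. So the rank of the defining equations may be computed using all
$\xi\in\g$. We write $A,W,P$ for the translated lattices at $z$, and use primes
for $z'$.

\medskip\noindent{\em Step 1: the splitting type.}
The pair $(A,t\Omega)$, with the form $t^{-1}(\ ,\ )$, is an orthogonal bundle
on the projective $t$-line. By the Birkhoff--Grothendieck theorem, $M$ has a
basis $e_0,\dots,e_{n+1}$ with
$$
A=\bigoplus\C[t]\,e_i,\qquad \Omega=\bigoplus t^{k_i-1}\C[t^{-1}]\,e_i ,
$$
where $k_0\ge\dots\ge k_{n+1}$ and $k_{n+1-i}=-k_i$. In (1), at most one $k_i$
is positive. Indeed, $\ev(A\cap\bar A)$ is isotropic and stable under
conjugation, and the form is Lorentzian.

For a lattice $L$, the locus where $\dim L\cap\Omega$ stays constant has the
linearized equations
$$
\la\zeta v,w\ra=0,\qquad v\in L\cap\Omega,\quad w\in L^\vee\cap\Omega .
$$
Let $\rho$ be the dimension of the complex span of these $v\wedge w$ in $\g$.
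The equations have real rank at least $\rho$ in (1), and $2\rho$ in (2).

If $tA\cap\Omega\ne0$, take $L=tA$. Then $L^\vee\cap\Omega$ contains
$t^{-1}e_i$ whenever $k_i\ge0$. So $\rho\ge n$ in (1), and $\rho\ge n/2$ in
(2). If $tA\cap\Omega=0$ and $\dim A\cap\Omega\ge3$, then we are in case (2)
and $e_0,e_1,e_2\in A\cap\Omega$. Taking $L=A$ gives $\rho\ge3$. Since
$\dim A\cap\Omega$ is odd, we conclude that, outside codimension $6$,
$$
(k_i)=(1,0,\dots,0,-1),\qquad A\cap\Omega=\C v,\qquad v=e_0 .
$$
We assume this from now on, at both $z$ and $z'$. In (1) we take $v$ and $v'$
real. For $i\le n$ we have $(v,e_i)\in t\C[t]\cap\C[t^{-1}]=0$. So the
$R$-module $v^\perp$ has the basis $e_0,\dots,e_n$.

\medskip\noindent{\em Step 2: sublattices.}
Let $L$ be $P$ or $A\cap A'$, and put $r=\dim A/L$. Consider the condition
$v\in L$. We use only those $\xi$ which preserve $A$. They fix $A$, $\Omega$
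and the line $\C v$, and move $L$. The vectors $\xi v$ fill $A\cap v^\perp$:
take $\xi=t^{-1}a\wedge x$, with $a\in A$ and $(a,v)=t$.

Suppose $v\notin tL^\vee$. The annihilator of $A\cap v^\perp$ in
$(A/L)^*=L^\vee/A$ is $(L^\vee\cap(A+Rv))/A$, which is zero. So the equation
$v\in L$ has real rank $2r$.

Suppose $v\in tL^\vee$. Then the class $[v]\ne0$ lies in the subspace
$$
J=(A\cap tL^\vee)/tA\ \subset\ A/tA .
$$
Since $L^\vee$ is $W$ or $A+A'$, the subspace $J$ is isotropic for
$t^{-1}(\ ,\ )$ modulo $t$. The classes $[\xi v]$ fill $[v]^\perp$. So the
equation $[v]\in J$ has real rank at least $2(n+1-\dim J)\ge n$.

Thus $v\in L$ has codimension at least $\min(2r,n)$.

\medskip\noindent{\em Step 3: double points.}
Suppose $v\notin A'$. Then $v$ and $v'$ are independent over $R$. Otherwise, as
both are basis vectors, $v'$ would be a scalar multiple of some $t^jv$. Here
$j=0$, because both vectors are real in (1), and both lie in
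$B\setminus t^{-1}B$ in (2).

Consider the condition that $\ev v$ and $\ev v'$ span the same line. Where it
holds, scale them to be equal. Write $\zeta v=a-b$ with $a\in A$ and
$b\in\Omega$. The variation of $v$ is then $\xi^*v-b$, modulo $\C v$. The same
applies to $v'$. So the linearized equation is
$$
\ev b-\ev b'\equiv0\pmod{\ev v'} .
$$
Choose $p\in M$ with $(p,v)=0$ and $f=(p,v')\ne0$. Take $\zeta=p\wedge x$,
with $x\in v^\perp\cap v'^\perp$. In (1) we take $p$ real and $x$ imaginary;
such $x$ span $v^\perp\cap v'^\perp$ over $\C$. Then
$$
\zeta v=0,\qquad \zeta v'=fx=\sum_{i=0}^nx_ie_i' .
$$
We may take $b=0$. Up to sign, the $n$ coordinates of $\ev b'$ modulo $\ev v'$
are $\theta(x_1),\dots,\theta(x_n)$. Here $\theta$ is the sum of the
coefficients of the negative powers of $t$ in (1), and the coefficient of
$t^{-1}$ in (2).

As $x$ runs over $v^\perp\cap v'^\perp$, the vectors $(x_1,\dots,x_n)$ form a
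submodule of $R^n$ of rank at least $n-1$. Suppose $w\in\C^n$ satisfies
$\theta(\sum w_ix_i)=0$ on this submodule. Replacing $x$ by $t^jx$, for all
$j$, gives $\sum w_ix_i=0$. Such $w$ form a space of dimension at most $1$. So
the condition has real codimension at least $n-1$.

\medskip\noindent{\em Step 4: the dimension count.}
All of the conditions are semi-algebraic in $(z,z',s,u)$. The space $X\times I$
has dimension at most $3$. By Step 1, and Step 2 with $L=P$, a general $u\in O$
gives $P\cap\Omega=0$ everywhere on it.

Next take $L=A\cap A'$. Since the curves are injective, $r\ge2$. By
admissibility, the pairs with $r=2$ lie in a proper algebraic subset of
$X\times X$ for each $s$. So they form a set of dimension at most $3$ in
$X\times X\times I$, and there the condition $v\in A'$ has codimension at least
$4$. The remaining triples form a set of dimension at most $5$, and there the
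codimension is at least $6$. Finally, $n-1>\dim(X\times X\times I)$ by our
assumption on $I$. Hence $z\mapsto[\ev v(z)]$ is injective for all $s$, when
$u$ is general. This proves (1).

In (2), it remains to see that this holomorphic map is an immersion. If
$v_z-cv\in t^{-1}B$, then $t(v_z-cv)\in tW\cap B\subset P\cap B=0$. So
$v_z\in A$ and $v\in P$, a contradiction.
\end{proof}

\section{The $\C^*$-Action}\label{sec:flow}

Assume $n\ge6$. Choose isotropic planes $J,J'\subset V_1$ in duality, and set
$$
K_0=V_0\oplus\lambda J\oplus\lambda^{-1}J',\qquad
K_1=\lambda\,\bigl(V_1\cap(J+J')^\perp\bigr),\qquad K_{j+2}=tK_j .
$$
Then $M=\bigoplus_{j\in\Z} K_j$, with $\dim K_0=8$ and $\dim K_1=n-6$. The form
is constant and non-degenerate on $K_0$. Let $s\in\C^*$ act on $K_j$ by $s^j$.
This action preserves $\la\ ,\ \ra$ and rescales $t$. It therefore preserves
$\cL$ and $\cC_d$.

Let $Q$ be the family of maximal isotropic subspaces $E\subset K_0$ to which
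$U_0\oplus\lambda J$ belongs. The lattices $E\oplus K_{>0}$ are fixed points of
the action, and we regard $Q$ as a subvariety of $\cL$ in this way. By triality
\cite{Ch}, the pure spinors embed $Q$ as a smooth quadric in $\PP^7$, with the
following properties.
\begin{enumerate}
\item[(i)] The determinant of the tautological bundle is $\cO_Q(-2)$.
\item[(ii)] The non-zero null vectors in $T_EQ=\bigwedge^2E^*$ are the forms of
rank $2$.
\item[(iii)] Two points $E,E'$ of the quadric are orthogonal if and only if
$E\cap E'\ne0$.
\end{enumerate}

\begin{defin}
A spinor curve is an admissible Willmore curve with values in $Q$. Denote by
$\cS_d\subset\cC_d$ the locus of spinor curves.
\end{defin}

The condition $(W^{(1)},W)\subset\C[t]$ holds for every curve in $Q$, since
$(K_{\ge0},K_{\ge0})\subset\C[t]$. So $\cS_d$ consists of the embeddings
$X\to Q$ of degree $d$ which have null tangent vectors and pass through two
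non-orthogonal points.

\begin{prop}\label{prop:flow}
If $n\ge7$, then every curve in $\cC_d$ can be joined to $\cS_d$ by a path in
$\cC_d$.
\end{prop}

We first put the curve in a position where its limit under the action exists.
If $A\in\cL$ and $A\cap K_{<0}=0$, let $E(A)\in Q$ be the image of
$A\cap K_{\le0}$ in $K_0$.

\begin{lemma}\label{lem:position}
Let $n\ge7$ and $A\in\cC_d$. After a translation by an element of $G$, we have
$A(z)\cap K_{<0}=0$ for all $z$, the map $z\mapsto E(A(z))$ is an embedding,
and $E(A(z))\cap E(A(z'))=0$ for some $z,z'$.
\end{lemma}

\begin{proof}
Choose a maximal isotropic $\Pi\subset K_0$ which is not in $Q$, and put
$B=\Pi\oplus K_{<0}$. Proposition \ref{prop:general} (2) gives an embedded
curve in $\PP(B/t^{-1}B)=\PP^{n+1}$. Its secant variety, which includes its
tangent lines, has dimension at most $3$.

Let $\Pi'$ be an isotropic complement to $\Pi$ in $K_0$. The form $t(\ ,\ )$ is
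constant and non-degenerate on
$$
\Pi\oplus K_{-1}\oplus t^{-1}\Pi'\ \cong\ B/t^{-1}B .
$$
The special orthogonal group of this space is a subgroup of $G$ preserving $B$.
It has two orbits on $\PP^{n+1}$, a quadric and its complement. The linear
space $\PP(K_{<0}/t^{-1}B)$ has codimension $4$. It is not contained in the
quadric, because $K_{-1}\ne0$. So it has codimension $4$ in each orbit. By
Kleiman's theorem \cite{Kl}, it misses a general translate of the secant
variety.

After this translation, $A(z)\cap K_{<0}=0$, and the projection of
$A(z)\cap B$ to $\Pi$ embeds $X$ in $\PP(\Pi)$. That projection is
$E(A(z))\cap\Pi$. The first two assertions follow, and they persist under small
translations.

Now choose $z,z'$ with $\delta(A(z),A(z'))\ge4$. The $G$-orbits on
$\cL\times\cL$ are indexed by the dominant coweights
$\mu=(\mu_1,\dots,\mu_l)$ of $\mathrm{Spin}_{n+2}$, and their closures are
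ordered by dominance \cite[\S2.1]{Zh}. On the orbit of $\mu$ we have
$\delta=\sum|\mu_i|$. Since $n\ge7$, the type is $B_l$ with $l\ge4$, or $D_l$
with $l\ge5$.

We claim that $\delta\ge4$ implies $\mu\ge(1,1,1,1,0,\dots,0)$. Indeed,
$\delta$ is even and $|\mu_1|+\dots+|\mu_k|\ge\min(k,4)$ for all $k$. In type
$D_l$ one also needs $\mu_1+\dots+\mu_{l-1}-|\mu_l|\ge4$. This is clear if
$\mu_l=0$. Otherwise the left side is even and at least $l-2\ge3$.

A pair of complementary members of $Q$ has relative position
$(1,1,1,1,0,\dots,0)$. It therefore lies in the closure of the orbit of
$(A(z),A(z'))$. So some translate of the latter pair has projections $E$ which
are defined and complementary. On a polynomial family through this translation,
that property holds on a non-empty Zariski open set. In particular, it holds
for arbitrarily small $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
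Every element of $G$ is joined to the identity by a polynomial family. So we
may assume that $A$ is as in Lemma \ref{lem:position}. By duality,
$A(z)+K_{\le0}=M$. The intersections $A(z)\cap K_{\le j}$ thus have dimensions
independent of $z$, and their graded pieces are $E(A(z)),K_1,K_2,\dots$.

Take a local frame adapted to this filtration, modulo $K_{>c}$ for large $c$.
Apply $s\in\C^*$ and rescale each vector by its leading power of $s$. This
shows that the family $s\cdot A(z)$ extends holomorphically in $(z,1/s)$ to
$s=\infty$, with limit
$$
A_\infty(z)=E(A(z))\oplus K_{>0}.
$$
The derivative of $A_\infty$ is a skew form, and it has rank at most $2$ by
continuity. It is non-zero because $A_\infty$ is an embedding. So $A_\infty$ is
a Willmore curve of degree $d$. It is admissible by Lemma \ref{lem:position}.
\end{proof}

\section{Connectedness of the Locus of Spinor Curves}\label{sec:connected}

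The remaining step concerns only rational curves on a quadric.

\begin{prop}\label{prop:connected}
The locus $\cS_d$ is empty for $d\le3$. It is non-empty and path connected for
$d\ge4$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group of orientation preserving diffeomorphisms of $S^2$ is connected
\cite{Sm}. So we may restrict to conformal immersions of $X$. By Theorem
\ref{thm:corr}, we may assume that they are of the form $y_A$. The case $d=1$
is that of the round spheres, which form one orbit of the identity component of
the M\"obius group.

(1) We may enlarge $n$, and so assume $n\ge7$. A non-round embedding gives a
point of $\cC_d$, by Proposition \ref{prop:necessary}. Propositions
\ref{prop:flow} and \ref{prop:connected} imply $d\ge4$.

(2) Apply Proposition \ref{prop:general} (1) to a curve in $\cS_d$.

(3) Let $y_{A_0}$ and $y_{A_1}$ be embeddings of energy $4\pi d$, with $d\ge4$.
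By Propositions \ref{prop:necessary}, \ref{prop:flow} and
\ref{prop:connected}, there is a semi-algebraic path $A_s$ from $A_0$ to $A_1$
in $\cC_d$. Proposition \ref{prop:general} (1) gives a path $g(u)A_s$ of
regular curves which define embeddings. Regularity and embeddedness are open
conditions, and $u$ is as small as we wish. So the paths $g(\tau u)A_0$ and
$g(\tau u)A_1$, $0\le\tau\le1$, have the same properties. Since $y_A$ depends
continuously on $A$ in the $C^\infty$ topology, the three paths together join
$y_{A_0}$ to $y_{A_1}$ in $\cE_d(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:connected}]
Let $\cP_d$ be the space of polynomials of degree at most $d$. Let
$\Sigma\subset\PP(\cP_d^*)$ be the secant variety of the rational normal curve
of evaluations $\ev_x$, $x\in X$. A tuple of elements of $\cP_d$ defines an
embedding of degree $d$ if and only if no $\phi\in\Sigma$ kills all of them.

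Choose coordinates in which $Q$ is given by $\sum_{i=1}^4a_ib_i=0$. To
$\ell=(a,b)\in\cP_d^4\oplus\cP_d^4$ we attach the symmetric polynomial
$$
\gamma_\ell(x,y)=\sum_{i=1}^4\bigl(a_i(x)b_i(y)+b_i(x)a_i(y)\bigr),
$$
which is the inner product of $\ell(x)$ and $\ell(y)$. We also view
$\gamma_\ell$ as a bilinear form on $\cP_d^*$. A symmetric polynomial vanishes
to even order along the diagonal. Hence $\ell$ and its derivative are null if
and only if $\gamma_\ell$ lies in
$$
\Gamma=(x-y)^4\,\Sym^2\cP_{d-4}\ \subset\ \Sym^2\cP_d .
$$
So $\cS_d$ consists of the embeddings $[\ell]$ of degree $d$ with
$0\ne\gamma_\ell\in\Gamma$. There are none for $d\le3$. Assume $d\ge4$.

For $T\in\Gr=\Gr(4,\cP_d)$, consider the natural map
$$
\rho_T:\Gamma\longrightarrow\Sym^2(\cP_d/T).
$$
Its source and target both have dimension $\binom{d-2}{2}$. If $a$ is a basis
of $T$, then $\ker\rho_T$ consists of the elements of $\Gamma$ of the form
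$\gamma_{(a,b)}$. Let $\Theta\subset\Gr$ be the zero scheme of $\det\rho_T$. It
is non-empty, since $(x-y)^4\in\ker\rho_T$ when $\cP_2\subset T$. Thus $\Theta$
is either $\Gr$ or an ample divisor in it. In both cases it is connected and
Cohen--Macaulay.

For $\phi\in\Sigma$, set
$$
Z_\phi=\{T\in\Gr\ :\ \phi(T)=0,\ \mbox{ and }\ \gamma(\phi,\cdot)=0
\mbox{ for some }0\ne\gamma\in\ker\rho_T\}.
$$
The union $Z$ of the $Z_\phi$ is closed. By Lemma \ref{lem:codim} below, it has
codimension at least $3$ in $\Gr$. A connected Cohen--Macaulay scheme stays
connected when a closed subset of codimension at least $2$ is removed
\cite{Ha}. Hence $\Theta\setminus Z$ is non-empty and connected.

Let $\cS^\circ$ be the set of $\ell=(a,b)$ such that $a$ is a basis of some
$T\in\Theta\setminus Z$ and $0\ne\gamma_\ell\in\Gamma$. By the definition of
$Z$, each such $\ell$ gives a point of $\cS_d$. The variety of pairs
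$(T,[\gamma])$, with $\gamma\in\ker\rho_T$, is proper over $\Theta\setminus Z$,
and its fibers are projective spaces. So it is connected. The set $\cS^\circ$
is a fiber bundle over it, with fiber
$\mathrm{GL}_4\times\C^*\times\bigwedge^2\C^4$. Therefore $\cS^\circ$ is
non-empty and connected.

It remains to move any $[\ell]\in\cS_d$ into $\cS^\circ$ by an element of
$\mathrm{SO}_8$. The secant variety of the curve $[\ell]$ is irreducible of
dimension at most $3$, and it is not contained in $Q$. So it meets $Q$ in
dimension at most $2$. Next, let $m\ge4$ be the order of vanishing of
$\gamma_\ell$ along the diagonal. At a general point, the Gram matrix of
$\ell,\ell',\dots,\ell^{(m)}$ is anti-triangular and non-singular. So the
orthogonal complement of the span of $\ell$ has projective dimension at most
$2$.

By Kleiman's theorem on $Q$, after a general translation the three-dimensional
linear space $\{a=0\}\subset Q$ misses both the secant variety and this
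complement. Then $a$ defines an embedding of degree $d$, and its four entries
are independent. Their span lies in $\Theta\setminus Z$, as required.
\end{proof}

\begin{lemma}\label{lem:codim}
The set $Z$ has codimension at least $3$ in $\Gr$.
\end{lemma}

\begin{proof}
The Grassmannian $\Gr_\phi=\Gr(4,\ker\phi)$ has codimension $4$ in $\Gr$. The
points of $\Sigma$ are evaluations, tangent functionals and secant functionals.
They depend on $1$, $2$ and $3$ parameters, respectively. So it suffices to show
that $Z_\phi$ has codimension at least $1$ in $\Gr_\phi$ when $\phi$ is
tangent, and at least $2$ when $\phi$ is secant. Choose the coordinate on $X$
so that $\phi$ is
$$
f\mapsto f'(0)+cf(0)\qquad\mbox{or}\qquad
f\mapsto f(p)+cf(q),\quad p\ne q,\ c\ne0 .
$$

We begin with a computation. Suppose that $\gamma(\phi,\cdot)=0$ and
\begin{equation}\label{eq:factor}
\gamma(x,y)=(x-y)^4\,w(x)\,w(y)\,\eta(x,y),
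\end{equation}
where $w$ has no zero on the support of $\phi$.

If $\phi$ is tangent and $\eta=\alpha_0+\alpha_1(x+y)+\alpha_2xy$, the
condition becomes
$$
4\eta(0,y)=y\,\bigl(\eta_x(0,y)+c'\eta(0,y)\bigr)
$$
for a constant $c'$. Comparing coefficients gives $\eta=0$.

If $\phi$ is secant and $\eta\in\Sym^2\cP_2$, the condition says that
$(p-y)^4\eta(p,y)$ equals $(q-y)^4\eta(q,y)$ times a non-zero constant. So both
vanish, and
\begin{equation}\label{eq:eta}
\eta=\alpha\,(x-p)(x-q)(y-p)(y-q),\qquad\alpha\in\C .
\end{equation}
Taking $w=1$, we see that $Z_\phi$ is empty in both cases if $d\le5$.

Let $d\ge6$ and $m=d-5$. Choose general points $x_1,\dots,x_m,y_1,\dots,y_m$.
Up to scale, there is a unique non-zero $f_i\in\cP_d$ which is killed by $\phi$
and is divisible by
$$
(y-x_i)^4(y-y_i)\prod_{j\ne i}(y-x_j),
$$
a polynomial of degree $d-1$. No two of the $f_i$ are proportional, as one sees
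from their orders of vanishing at the $x_i$. Choose a general line
$\Lambda\subset\PP(\cP_d^*)$. Then each $\psi\in\Lambda$ kills at most one
$f_i$, and a general $\psi\in\Lambda$ kills none.

For small $\epsilon\ne0$ and $\psi\in\Lambda$, let
$T(\epsilon,\psi)\in\Gr_\phi$ be the common kernel of the $d-3$ independent
functionals
$$
\phi,\qquad\psi,\qquad \ev_{x_i}+\epsilon\,\ev_{y_i}\quad(1\le i\le m).
$$
Suppose that $T(\epsilon,\psi_\epsilon)\in Z_\phi$ along a sequence
$\epsilon\to0$. The corresponding forms $\gamma_\epsilon$ vanish on the span of
these functionals. As polynomials they vanish on the diagonal, so the isotropy
of $\ev_{x_i}+\epsilon\ev_{y_i}$ means that $\gamma_\epsilon(x_i,y_i)=0$.
Normalize and pass to a limit. We obtain $\psi\in\Lambda$ and
$0\ne\gamma\in\Gamma$ with
$$
\gamma(\phi,\cdot)=0,\qquad\gamma(x_i,x_j)=\gamma(x_i,y_i)=0,\qquad
\psi\bigl(\gamma(x_i,\cdot)\bigr)=0 .
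$$
Thus $\gamma(x_i,\cdot)$ is a multiple of $f_i$, and it is zero unless
$\psi(f_i)=0$.

\medskip\noindent{\em Case 1}: $\phi$ is tangent.

\noindent Take $\psi_\epsilon=\psi$ fixed and general. Then
$\gamma(x_i,\cdot)=0$ for all $i$. So (\ref{eq:factor}) holds with
$w(x)=\prod_i(x-x_i)$ and $\eta\in\Sym^2\cP_1$. This gives $\gamma=0$, a
contradiction. Hence $Z_\phi\ne\Gr_\phi$.

\medskip\noindent{\em Case 2}: $\phi$ is secant.

\noindent Allow any $\psi_\epsilon\in\Lambda$. After renumbering,
$\gamma(x_i,\cdot)=0$ for $i\ge2$. So (\ref{eq:factor}) holds with
$w(x)=\prod_{i\ge2}(x-x_i)$ and $\eta\in\Sym^2\cP_2$. Now (\ref{eq:eta}) and
$\gamma(x_1,y_1)=0$ give $\gamma=0$, a contradiction. For small $\epsilon$,
therefore, the line $\{T(\epsilon,\psi):\psi\in\Lambda\}$ misses $Z_\phi$. A
hypersurface in a Grassmannian meets every line. So $Z_\phi$ has codimension at
least $2$ in $\Gr_\phi$.
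\end{proof}

\end{document}
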